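\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{coroll}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[teo]{Remark}
\newtheorem{ex}[teo]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\begin{document}

\title{Ergodicity of Open Quantum Systems with H\"ormander type couplings of Arbitrary Strength}
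\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent\textbf{Abstract}: {\em We prove that a confined quantum system, coupled linearly to a thermal Bose field with non-degenerate spectral density, returns to equilibrium at every coupling strength and every positive temperature, unless a symmetry prevents it. For a finite-level system between Ohmic reservoirs with analytic form factors and arbitrary temperatures, we prove exponential convergence to a unique steady state, again with no small parameter.}}

\tableofcontents

\section{Introduction}
A small quantum system in contact with an infinite heat bath is expected to forget its initial condition. For a bath described by a free Bose field this property, called return to equilibrium, was established for the spin-boson model in \cite{J-P1}. It was later obtained for more general models, under weaker regularity assumptions or uniformly in the temperature (\cite{B-F-S}, \cite{Me}, \cite{D-J}, \cite{F-M}, \cite{DR-K}). With several baths at different temperatures one asks instead for convergence to a non-equilibrium steady state (\cite{M-M-S}, \cite{DR-K}, and \cite{J-P3} for Fermi fields). All these works need a small coupling constant and a Fermi golden rule condition. Recent quantitative results on thermalisation by a bath, such as \cite{S-S-A-F-R}, also rely on weak coupling. At large coupling, ergodicity of the spin-boson model was proved in \cite{K-M-S}, with the tunnelling amplitude as the small parameter, and general spectral information was obtained in \cite{Mo}. To our knowledge, outside explicitly solvable models, both problems have remained open when no parameter is small, even for a two-level system (see \cite{Mo} and the review \cite{T-M-C-A}). For classical particles, on the other hand, non-perturbative theorems are available in \cite{J-P2} and \cite{E-P-R}.

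In this paper we solve both problems under a non-degeneracy assumption on the bath. Theorem \ref{thmA} concerns a single temperature. It states that the Liouvillean has purely absolutely continuous spectrum apart from a simple eigenvalue at zero, provided that only scalars commute with the Hamiltonian of the small system and with the coupling operators. This condition is also necessary. No smoothness of the form factors is required. Theorem \ref{thmB} concerns finite-level systems and Ohmic baths with analytic form factors, at arbitrary temperatures. Under the same algebraic condition it gives exponential convergence to a unique steady state.

Our gradient bound in Section 3 is in the spirit of the work of Dragoni, Kontis and Zegarli\'nski \cite{D-K-Z} on H\"ormander type diffusions in infinite dimensions. They obtain ergodicity, with no reference measure, from a \emph{complete gradient}, that is, a family of derivations closed under commutation with the terms of the generator. A dilation in the generator then damps this gradient. For us the derivations are those of the Bose field, and the damping is the escape of radiation. In a weighted space this escape becomes precisely a dilation term. In \cite{D-K-Z} the dilation has to be large enough to dominate the commutator terms. Here it may be arbitrarily weak. We show, however, that the commutator terms involve only a compact set of directions, so that just a finite dimensional obstruction is left. The main new step is the removal of this obstruction without using an invariant state.

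Several other ingredients are borrowed. Asymptotic fields go back to \cite{HK}. The comparison of incoming with outgoing fields is used for classical systems in \cite{Tr} and \cite{J-P2}. Our weighted space combines the complex translation of \cite{J-P1} with the hierarchy of \cite{T-K}, and the passage from a gradient bound to quasi-compactness follows the pattern of \cite{He}. Auxiliary modes with non-Hermitian couplings, which enter our last proof, are known from numerical work \cite{L-A-C-N}.

Section 2 introduces the model, gives examples and treats equilibrium. In Section 3 we construct a semigroup which encodes the dynamics out of equilibrium, prove a complete gradient bound for it, and deduce exponential ergodicity. We finish with the cases which remain open.

\section{Equilibrium case}
Let $H_S$ be a self-adjoint operator on a separable Hilbert space $\cK$, bounded below and with compact resolvent. Let $Q_1,\dots,Q_m$ be bounded self-adjoint operators on $\cK$. We fix a separable Hilbert space $\fg$ with a conjugation and put
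\[
\fk=L^2(\R,ds;\fg),\qquad f_t(s)=e^{its}f(s).
\]
Scalar products are linear in the second argument. On the symmetric Fock space $\cF(\fk)$ we have the operators $a(f)$, $a^*(f)$, the number operator $N$, the fields $\phi(f)=a(f)+a^*(f)$ and the Weyl operators $W(f)=e^{i\phi(f)}$. We write $\Gamma$, $d\Gamma$ for second quantisation and $e(z)=\sum_n z^{\otimes n}/\sqrt{n!}$ for the exponential vectors. Given $g_1,\dots,g_m\in\fk$, we consider on $\cK\otimes\cF(\fk)$ the operator
\begin{equation}\label{K}
K=K_0+V,\qquad K_0=H_S+d\Gamma(s),\qquad V=\sum_{j=1}^m Q_j\otimes\phi(g_j).
\end{equation}
The coupling constant is included in the $g_j$, whose size is never restricted. Our condition on the small system is
\begin{equation}\label{H}
\{e^{itH_S},\,Q_1,\dots,Q_m:\ t\in\R\}'=\C1.
\end{equation}

\begin{rem}
If $\dim\cK<\infty$, Lemma \ref{closure} below shows that \eqref{H} holds exactly when the $Q_j$ and their iterated commutators with $H_S$ generate the full matrix algebra. In this sense it is a H\"ormander type condition. It cannot be dropped, since a non-scalar element of the commutant in \eqref{H} is a conserved quantity.
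\end{rem}

A bath at inverse temperature $\beta\in(0,\infty)$ is described in the Araki--Woods representation, written as in \cite{J-P1}. For $\chi:(0,\infty)\to\fg$ with $(1+s^{-1/2})\chi\in L^2$ we set
\begin{equation}\label{glue}
\chi^\beta(s)=|1-e^{-\beta s}|^{-1/2}\begin{cases}\chi(s),&s>0,\\ \overline{\chi(-s)},&s<0.\end{cases}
\end{equation}
Then $\mathrm{Im}\la\chi^\beta,\eta^\beta\ra=\mathrm{Im}\la\chi,\eta\ra$. The operators $W(\chi^\beta)$ generate a factor $\mathcal R$, on which the vacuum $e(0)$ is the thermal state. The algebra of observables is $\cM=\mathcal B(\cK)\otimes\mathcal R$.

In the equilibrium problem $g_j=\chi_j^\beta$ and $\mathrm{Tr}\,e^{-\beta H_S}<\infty$. We assume that the spectral density $J_{jl}(s)=\la\chi_j(s),\chi_l(s)\ra_\fg$ is non-degenerate in the following sense: there is an open set $O\subset(0,\infty)$, with complement of measure zero, such that
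\begin{equation}\label{N}
J(s)\ \text{is invertible a.e. and}\ \|J^{-1}\|\in L^1_{loc}(O).
\end{equation}

\begin{ex}\label{ex1}
Condition \eqref{N} holds if $J$ is diagonal with entries $\alpha_j s^pe^{-s/\Lambda}$, for any $\alpha_j,p,\Lambda>0$. The following systems satisfy \eqref{H}.

\noindent(1) The spin-boson model: $H_S=\Delta\sigma^x+\varepsilon\sigma^z$ and $Q_1=\sigma^z$, with $\Delta\neq0$.

\noindent(2) A finite XXZ chain with non-zero hopping, when $\sigma^x_1$ and $\sigma^y_1$ are among the $Q_j$. Commutators with $H_S$ produce the spin operators of each site from those of the preceding sites.

\noindent(3) A Schr\"odinger operator on $\R^m$ with a continu confining potential, and $Q_j=\arctan x_j$. An operator in the commutant is a multiplication operator, and it is constant because the heat kernel is strictly positive.
\end{ex}

\subsection{Associated dynamics}
The operator $K$ is essentially self-adjoint on the finite particle vectors in the domain of $K_0$. Indeed, if $K^*\Psi=\pm i\Psi$, the $n$-particle components satisfy $\sum_{l\le n}\|\Psi_l\|^2\le C\sqrt{n+1}\,\|\Psi_n\|\|\Psi_{n+1}\|$. Since $\sum_n\|\Psi_n\|\|\Psi_{n+1}\|<\infty$, this forces $\Psi=0$. We put
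\[
\tau_t(A)=e^{itK}Ae^{-itK},\qquad \tau^0_t(A)=e^{itK_0}Ae^{-itK_0},\qquad Q_j(t)=\tau_t(Q_j).
\]
With $a^\#$ standing for $a$ or $a^*$, we have
\[
\|a^\#(f_1)\cdots a^\#(f_n)\Psi\|\le \sqrt{n!}\,2^{n/2}\|f_1\|\cdots\|f_n\|\,\|2^{N/2}\Psi\|.
\]
Hence Dyson series with a perturbation linear in the fields converge for all times on $\cD=\bigcap_{r>1}\mathrm{Dom}\,r^N$ and preserve this space. All computations with unbounded operators are made on $\cD$. In particular $G_t=e^{itK_0}e^{-itK}$ is a bijection of $\cD$, and
\begin{equation}\label{G}
\dot G_t=-i\sum_j\tau^0_t(Q_j)\,\phi(g_{j,t})\,G_t.
\end{equation}
For $f\in\fk$ we set
\begin{equation}\label{uf}
u^f_j(t)=\la f,g_{j,t}\ra,\qquad k^f_j(t)=2\,\mathrm{Im}\,u^f_j(t).
\end{equation}
Differentiating $G_t^{-1}\phi(f)G_t$ we obtain
\begin{equation}\label{field}
\tau_t(\phi(f_{-t}))=\phi(f)+\sum_j\int_0^tk^f_j(r)Q_j(r)\,dr.
\end{equation}
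This is an identity of self-adjoint operators, because $\cD$ is a core for $\phi(f)$.

\begin{lemma}\label{closure}
Assume \eqref{H} and let $\mathcal C=\{B\otimes1:\ B\in\mathcal B(\cK),\ [B,Q_j]=0\text{ for all }j\}$. If $\tau^0_t(Y)\in\mathcal C$ for all $t\ge0$, or if $\tau_t(Y)\in\mathcal C$ for all $t\ge0$, then $Y$ is a scalar.
\end{lemma}
\begin{proof}
In the first case let $Y_\nu$ be the weak limit of $T^{-1}\int_0^Te^{-i\nu t}\tau^0_t(Y)dt$. It exists since $H_S$ has discrete spectrum, and it belongs to $\mathcal C$. By \eqref{H}, both $Y_\nu^*Y_\nu$ and $Y_\nu Y_\nu^*$ are scalars. So a non-zero $Y_\nu$ is a multiple of a unitary which translates the spectrum of $H_S$ by $\nu$. As $H_S$ is bounded below, $\nu=0$. Thus $Y=Y_0$, which is a scalar by \eqref{H}.

In the second case $[V,\tau_t(Y)]=0$ on $\cD$. Hence the matrix elements of $\tau^0_{-t}\tau_t(Y)$ on $\cD$ have zero derivative, $\tau_t(Y)=\tau^0_t(Y)$ for $t\ge0$, and the first case applies.
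\end{proof}

For the rest of this section we are in the equilibrium setting. By the Trotter formula, $\tau_t$ preserves $\cM$. We use the following result of \cite{D-J-P} (see \cite{D-J} for its application to these models). Let $L_0$, $\Omega_0$, $\mathcal J$ be the standard Liouvillean, the $\beta$-KMS vector and the modular conjugation of $(\cM,\tau^0)$. Suppose that $V$ is self-adjoint and affiliated with $\cM$, that $L_0+V$ and $L_0+V-\mathcal JV\mathcal J$ are essentially self-adjoint, and that $\Omega_0\in\mathrm{Dom}\,e^{-\beta V/2}$. Then $\tau$ has a faithful normal $\beta$-KMS state $\omega$. In our case essential self-adjointness follows as for $K$, and $\Omega_0$ is an entire vector for $V$.

We let $\cM$ act on the GNS space of $\omega$, with cyclic and separating vector $\Omega$. The Liouvillean $L$ is defined by $e^{itL}A\Omega=\tau_t(A)\Omega$, and the modular operator is $e^{-\beta L}$. By Takesaki's theorem \cite{Ta}, for each $\tau$-invariant von Neumann subalgebra $\cM_1\subset\cM$ there is a conditional expectation $E:\cM\to\cM_1$, commuting with $\tau$, such that $E(A)\Omega$ is the orthogonal projection of $A\Omega$ on $\overline{\cM_1\Omega}$. In particular
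\begin{equation}\label{Tak}
A\in\cM,\quad A\Omega\in\overline{\cM_1\Omega}\quad\Longrightarrow\quad A\in\cM_1.
\end{equation}

\subsection{Complete Gradient Bounds}
Let $\mathcal T$ be the set of vectors $f=\chi^\beta$ for which $\chi$ has compact support in $O$ and all the functions $\varphi_j(s)=\la\chi(s),\chi_j(s)\ra_\fg$ are smooth. It is a real vector space, invariant under $f\mapsto f_t$. For $f\in\mathcal T$,
\[
k^f_j(t)=2\,\mathrm{Im}\int_0^\infty e^{its}\varphi_j(s)\,ds
\]
is a Schwartz function. The component of $\chi(s)$ in the span of the $\chi_j(s)$ is determined by $\varphi(s)$, and its squared norm is $\la\bar\varphi(s),J(s)^{-1}\bar\varphi(s)\ra$. By \eqref{N}, every $\varphi\in C_c^\infty(O;\C^m)$ occurs, and such functions are locally dense for this weighted norm. Writing $\hat k(s)=\int e^{its}k(t)dt$, we conclude that
\begin{itemize}
\item[(T1)] every $m$-tuple of real functions $k_j$ with $\hat k_j\in C_c^\infty(O\cup-O)$ equals $(k^f_j)$ for some $f\in\mathcal T$;
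\item[(T2)] the operators $W(f)$, $f\in\mathcal T$, generate $\mathcal R$.
\end{itemize}

According to \eqref{field}, the dynamics does not map the family of derivations $[\phi(f),\cdot\,]$ into itself. We therefore replace the fields by
\begin{equation}\label{asym}
\phi^\pm(f)=\phi(f)+\sum_j\int_0^{\pm\infty}k^f_j(r)Q_j(r)\,dr,\qquad W^\pm(f)=e^{i\phi^\pm(f)}\in\cM,\qquad f\in\mathcal T.
\end{equation}
Letting $t\to\pm\infty$ in \eqref{field} shows that the new family is closed:
\begin{equation}\label{cov}
\tau_t(W^\pm(f))=W^\pm(f_t).
\end{equation}
Let $\mathcal X^\pm$ be the set of operators $X=\int\gamma(r)W^\pm(f_r)dr$, with $f\in\mathcal T$ and $\gamma$ a Gaussian probability density. It is closed under adjoints. Each such $X$ is entire for the modular group, so $X\Omega=R_X\Omega$ for some $R_X\in\cM'$. The bounded operators
\[
\partial_X=X-R_X,\qquad \partial_XA\Omega=[X,A]\Omega,\qquad X\in\mathcal X^+\cup\mathcal X^-,
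\]
form our complete gradient.

\begin{prop}\label{gradA}
Let $X\in\mathcal X^\pm$. For a total set of vectors $\xi$,
\begin{equation}\label{L2}
\int_0^\infty\|\partial_Xe^{\pm itL}\xi\|^2dt<\infty.
\end{equation}
Moreover $\partial_X$ vanishes on the singular (pure point plus singular continuous) spectral subspace $\mathcal H_s$ of $L$.
\end{prop}
\begin{proof}
We treat the upper sign, the other being symmetric. Take $\xi=A\Omega$ with $A=B\otimes W(h)$, where $h=\eta^\beta$ and $\eta$ is bounded with compact support in $(0,\infty)$. These vectors are total. Since $k^{f_{-t}}_j(r)=k^f_j(r+t)$,
\[
\|W^+(f_{-t})-W(f_{-t})\|\le\sum_j\|Q_j\|\int_t^\infty|k^f_j|.
\]
Also $\|[W(f_{-t}),A]\|\le2\|B\|\,|\la f_{-t},h\ra|$, which is square integrable by Plancherel's theorem. So $t\mapsto\|[W^+(f_{-t}),A]\|$ is bounded on $\R$ and square integrable on $(0,\infty)$. The same holds for its convolution with $\gamma$, which by \eqref{cov} dominates $\|[\tau_{-t}(X),A]\|\ge\|\partial_Xe^{itL}\xi\|$. This proves \eqref{L2}.

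Fix a vector $\xi'$ and consider the complex measure $\varrho(I)=\la\xi',\partial_X1_I(L)\xi\ra$. By \eqref{L2} there is $F\in L^2(\R)$ with $\hat F=\hat\varrho$ on $(0,\infty)$. The finite measure $(1-i\lambda)^{-1}(\varrho-F\,d\lambda)$ has Fourier transform $\int_0^\infty e^{-r}(\hat\varrho-\hat F)(t+r)dr$, which vanishes for $t>0$. By the theorem of F. and M. Riesz, a finite measure whose Fourier transform vanishes on a half-line is absolutely continuous. Hence $\varrho$ is absolutely continuous. If $P_s$ is the projection on $\mathcal H_s$, we get $\la\xi',\partial_XP_s\xi\ra=0$, and so $\partial_XP_s=0$.
\end{proof}

\begin{lemma}\label{kernel}
Let $\cN=\cM\cap\{W^+(f),W^-(f):f\in\mathcal T\}'$. Then $\mathcal H_s\subset\overline{\cN\Omega}$.
\end{lemma}
\begin{proof}
It suffices to consider $\xi\in\mathcal H_s$ with compact spectral support. Then $\xi\in\mathrm{Dom}\,e^{-\beta L/2}$, so the map $A'\Omega\mapsto A'\xi$, $A'\in\cM'$, has a closure $T$ affiliated with $\cM$ (\cite{B-R}, Proposition 2.5.9). For $X\in\mathcal X^+\cup\mathcal X^-$ we have $R_X\xi=X\xi$, and therefore
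\[
TXA'\Omega=TA'R_X\Omega=A'R_X\xi=XA'\xi=XTA'\Omega.
\]
Thus $XT\subset TX$. These $X$ form a self-adjoint family which generates the same von Neumann algebra as the $W^\pm(f)$. Hence $T$ is affiliated with $\cN$, and $\xi=T\Omega\in\overline{\cN\Omega}$.
\end{proof}

\subsection{Return to equilibrium}
\begin{teo}\label{thmA}
Let $\beta\in(0,\infty)$, $g_j=\chi_j^\beta$ and $\mathrm{Tr}\,e^{-\beta H_S}<\infty$. Assume \eqref{H} and \eqref{N}. Then the spectrum of $L$ on $\Omega^\perp$ is purely absolutely continuous. Consequently, for every normal state $\rho$ and every $A\in\cM$,
\[
\lim_{t\to\pm\infty}\rho(\tau_t(A))=\omega(A).
\]
\end{teo}
\begin{proof}
By Lemma \ref{kernel}, the first claim follows if $\cN=\C1$. By \eqref{cov}, the algebras $\cN$ and $\cN^c=\cN'\cap\cM$ are $\tau$-invariant. Let $E$ be the conditional expectation on $\cN$ and put $q_j=E(Q_j)$. The bimodule property of $E$ gives $E(\cN^c)\subset\cN^c$.

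We first show that
\begin{equation}\label{split}
Q_j-q_j\in\cN^c.
\end{equation}
Let $k$ be real with $\hat k\in C_c^\infty(O\cup-O)$. By (T1), $\int_\R k(t)Q_j(t)dt$ is the closure of $\phi^+(f)-\phi^-(f)$ for some $f\in\mathcal T$. So it commutes with the unitaries of $\cN$ and lies in $\cN^c$. Applying $1-E$ we get $\hat k(L)(Q_j-q_j)\Omega\in\overline{\cN^c\Omega}$. The vector $(Q_j-q_j)\Omega$ is orthogonal to $\overline{\cN\Omega}\supset\mathcal H_s$, so its spectral measure is absolutely continuous. We let $\hat k\to1$ boundedly and almost everywhere, and \eqref{split} follows from \eqref{Tak}.

Next, for $f\in\mathcal T$, consider the self-adjoint operator
\[
p(f)=\sum_j\int_0^\infty k^f_j(t)\tau_t(q_j)\,dt\in\cN.
\]
By \eqref{asym} and \eqref{split}, $\phi(f)+p(f)$ commutes with $\cN$, and in particular with $p(f)$. Hence, on $\cN$ and for all real $r$,
\begin{equation}\label{Ad}
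\mathrm{Ad}\,W(rf)=\mathrm{Ad}\,e^{-irp(f)},\qquad \mathrm{Ad}\,e^{irQ_j}=\mathrm{Ad}\,e^{irq_j}.
\end{equation}
The automorphisms $\mathrm{Ad}\,W(rf)$ commute with one another and with $\mathrm{Ad}\,e^{ir'Q_j}$. So if $p=p(f)$, and $y$ is one of the $p(f')$ or $q_j$, the commutator $[p,y]$ is central in $\cN$. Then $e^{irp}ye^{-irp}=y+ir[p,y]$, and boundedness in $r$ gives $[p,y]=0$. By \eqref{Ad}, $p(f)$ now commutes with all $W(f')$, $f'\in\mathcal T$, and with all $Q_j$. Since $\mathcal R$ is a factor, (T2) yields $p(f)\in\mathcal C$.

Let $\ell$ be a normal functional vanishing on $\mathcal C$ and put $\theta(t)=\ell(\tau_t(q_j))1_{t\ge0}$. By (T1) and $\ell(p(f))=0$, the distribution $\hat\theta$ vanishes on $O$. It is also the boundary value of a function analytic in the upper half-plane. By the reflection principle this function is zero, so $\theta=0$. Hence $\tau_t(q_j)\in\mathcal C$ for $t\ge0$, and $q_j$ is a scalar by Lemma \ref{closure}. Then the $p(f)$ are scalars too, and \eqref{Ad} shows that $\cN\subset\mathcal C$. As $\cN$ is $\tau$-invariant, Lemma \ref{closure} gives $\cN=\C1$.

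Finally, let $\rho$ be the state given by a unit vector $A'\Omega$, $A'\in\cM'$. Then $\rho(\tau_t(A))=\la A'^*A'\Omega,e^{itL}A\Omega\ra\to\omega(A)$ by the Riemann--Lebesgue lemma. Such states are norm dense among normal states.
\end{proof}

\section{Extension to non-equilibrium}
From now on $\cK=\C^d$, and the $g_j$ in \eqref{K} need not correspond to a single temperature. We work on $\cK\otimes\cF(\fk)$ and assume no invariant state. Let $\check f(x)=(2\pi)^{-1/2}\int e^{isx}f(s)ds$, so that $\check f_t(x)=\check f(x+t)$. For $\mu>0$ let $\fk_\mu=\{f\in\fk:\ e^{\mu|x|}\check f\in L^2\}$. Our assumptions are
\begin{equation}\label{E}
g_1,\dots,g_m\in\fk_\mu\quad\text{for some }\mu>0,
\end{equation}
\begin{equation}\label{W}
g_1(s),\dots,g_m(s)\ \text{are linearly independent for every }s\in\R.
\end{equation}
The first is an analyticity condition of the type used in \cite{J-P1}, and it makes the $g_j$ continuous. For thermal baths the second means, at $s=0$, that the baths are Ohmic. It is enough to have these conditions after multiplying all the $g_j(s)$ by the same measurable unitary-valued function of $s$, since this is a unitary equivalence of the models.

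\begin{ex}
Couple each $Q_j$ to its own reservoir, with spectral density $\alpha_jse^{-2s^2/\Lambda^2}$ and inverse temperature $\beta_j$. Then $\fg=\C^m$, and by \eqref{glue} the only non-zero component of $g_j$ is the $j$-th one, equal to
\[
\Big(\frac{\alpha_js}{1-e^{-\beta_js}}\Big)^{1/2}e^{-s^2/\Lambda^2}.
\]
Conditions \eqref{E} and \eqref{W} hold for all $\alpha_j,\beta_j,\Lambda>0$. Together with Example \ref{ex1}, this covers the spin-boson model with two baths ($Q_1=Q_2=\sigma^z$) and the XXZ chain heated at its two ends.
\end{ex}

We denote by $\mathfrak A$ the linear span of the operators $B\otimes W(h)$, with $B\in M_d$ and $h\in\fk_\mu$. We denote by $\mathcal E$ the total set of vectors $\psi\otimes e(z)$, with $\psi\in\C^d$ and $z\in\fk_\mu$.

\subsection{Associated semigroup}
We begin with a general class of semigroups. Let $\fK$ be a separable Hilbert space and $Z_t=e^{-\mu t}U_t$, where $U_t$ is a strongly continuous unitary group on $\fK$. Give $M_d$ the Hilbert--Schmidt product and put $\HH=M_d\otimes\cF(\fK)$. We write $b$, $b^*$ for the annihilation and creation operators on $\cF(\fK)$, and keep the symbols $N$ and $\cD$. The generator $\LL_0$ of $\Gamma(Z_t)$ is normal, with real part $-\mu N$. Since $[b(F),N]=b(F)$, this real part plays the role of the dilation term of \cite{D-K-Z}. Consider
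\begin{equation}\label{gen}
\LL=\LL_0+\mathcal L+\sum_l\big(\Theta_l\,b^*(v_l)+\Theta'_l\,b(w_l)\big),
\end{equation}
where the sum is finite, $v_l,w_l\in\fK$, and $\mathcal L,\Theta_l,\Theta_l'$ are linear maps of $M_d$.

We have $\|(\LL-\LL_0)\xi\|\le C\|(N+1)^{1/2}\xi\|$. Therefore $\|(\LL-\LL_0)(\lambda-\LL_0)^{-1}\|<1$ for large $\lambda$, and
\begin{equation}\label{diss}
\mathrm{Re}\la\xi,\LL\xi\ra\le-\frac\mu2\|N^{1/2}\xi\|^2+c\|\xi\|^2,\qquad\xi\in\mathrm{Dom}\,\LL_0.
\end{equation}
By the Lumer--Phillips theorem, $\LL$ generates a strongly continuous semigroup $\T_t$ with $\|\T_t\|\le e^{ct}$. On $\cD$ it is given by its Dyson series.

We now associate such a semigroup with $\tau$. In the rest of this subsection elements of $\fk$ are regarded as functions of $x$, and bars denote pointwise conjugation in that variable. Take $\fK=\fk\oplus\fk$ and $(Z_tF)(x)=e^{-\mu t}F(x+t)$. For $\Psi=\psi\otimes e(z)$ and $\Psi'=\psi'\otimes e(z')$ in $\mathcal E$ put
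\[
\rho_{\Psi,\Psi'}=e^{\la z',z\ra}\,|\psi\ra\la\psi'|\otimes e(e^{-\mu x}z\oplus e^{-\mu x}\overline{z'})\in\HH.
\]
These vectors are total. We call $\hat A\in\HH$ the symbol of an operator $A$ if $\la\Psi,A\Psi'\ra=\la\rho_{\Psi,\Psi'},\hat A\ra$ for all $\Psi,\Psi'\in\mathcal E$. For $f,f'\in\fk_\mu$,
\begin{equation}\label{symb}
B\otimes e^{a^*(f)}e^{a(f')}\quad\text{has the symbol}\quad B\otimes e(e^{\mu x}f\oplus e^{\mu x}\overline{f'}).
\end{equation}
Weyl operators correspond, up to a scalar, to $f=ih=-f'$. The vectors $ie^{\mu x}(h\oplus\bar h)$, $h\in\fk_\mu$, form a real subspace whose complex span is dense in $\fK$. By analyticity of $F\mapsto e(F)$, the symbols of elements of $\mathfrak A$ are thus dense in $\HH$.

Consider the operators in \eqref{symb} and their derivatives in $f,f'$. On their symbols $\tau^0_t$ acts as $e^{it[H_S,\cdot]}\otimes\Gamma(Z_t)$. By the commutation relations, left and right multiplication by $\phi(g_j)$ act as $b^*(v_j)+b(w_j^\rL)$ and $b^*(v_j)+b(w_j^\rR)$ respectively, where
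\[
v_j=e^{\mu x}(g_j\oplus\bar g_j),\qquad w_j^\rL=e^{-\mu x}g_j\oplus0,\qquad w_j^\rR=0\oplus e^{-\mu x}\bar g_j.
\]
Write $Q_j^\rL B=Q_jB$, $Q_j^\rR B=BQ_j$ and $Q_j^\times=Q_j^\rL-Q_j^\rR$. We are led to the generator
\begin{equation}\label{ourL}
\LL=\LL_0+i[H_S,\cdot\,]+i\sum_j\big(Q_j^\times b^*(v_j)+Q_j^\rL b(w_j^\rL)-Q_j^\rR b(w_j^\rR)\big).
\end{equation}
For $A\in\mathfrak A$, times $r_0,\dots,r_n\ge0$ and linear maps $\Theta_1,\dots,\Theta_n$ of $M_d$, its semigroup satisfies
\begin{equation}\label{repr}
\la\Psi,\tau_{r_0}\Theta_1\tau_{r_1}\cdots\Theta_n\tau_{r_n}(A)\Psi'\ra=\la\rho_{\Psi,\Psi'},\T_{r_0}\Theta_1\T_{r_1}\cdots\Theta_n\T_{r_n}\hat A\ra.
\end{equation}
Indeed, the two sides are absolutely convergent Dyson series which agree term by term. Note also that $\T_t\hat1=\hat1$.

\subsection{Complete Gradient Bounds and quasi-compactness}
For an orthonormal basis $(F_n)$ of $\fK$, define the complete gradient
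\[
\nabla\xi=\sum_nF_n\otimes b(F_n)\xi\in\fK\otimes\HH,\qquad\|\nabla\xi\|=\|N^{1/2}\xi\|.
\]
\begin{prop}\label{qc}
Let $\T_t$ have a generator of the form \eqref{gen}. On $\mathrm{Dom}\,N^{1/2}$,
\begin{equation}\label{grad}
\nabla\T_t=(Z_t\otimes\T_t)\nabla+R_t,\qquad R_t\xi=\sum_l\int_0^tZ_rv_l\otimes\T_r\Theta_l\T_{t-r}\xi\,dr.
\end{equation}
Suppose moreover that $\sup_{t\ge0}|\la\eta,\T_t\xi\ra|<\infty$ for all $\eta$ and $\xi$ in two total subsets of $\HH$. Then there are $C,\kappa>0$ and finitely many projections $\Pi_\nu$ of finite rank, with $\nu\in\R$ and $\Pi_\nu\Pi_{\nu'}=0$ for $\nu\ne\nu'$, such that
\begin{equation}\label{asymT}
\T_t\Pi_\nu=\Pi_\nu\T_t=e^{i\nu t}\Pi_\nu,\qquad\Big\|\T_t-\sum_\nu e^{i\nu t}\Pi_\nu\Big\|\le Ce^{-\kappa t}.
\end{equation}
\end{prop}
\begin{proof}
Move $b(F)$ to the right through the Dyson series, using $b(F)\Gamma(Z_r)=\Gamma(Z_r)b(Z_r^*F)$ and $[b(F),b^*(v)]=\la F,v\ra$. On $\cD$ this gives
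\[
b(F)\T_t=\T_tb(Z_t^*F)+\sum_l\int_0^t\la F,Z_rv_l\ra\T_r\Theta_l\T_{t-r}\,dr.
\]
This is \eqref{grad}, which extends to $\mathrm{Dom}\,N^{1/2}$ because $\nabla$ is closed.

For $\xi\in\mathrm{Dom}\,\LL$, \eqref{diss} implies $\int_0^1\|\nabla\T_r\xi\|^2dr\le C\|\xi\|^2$. By \eqref{grad}, $\|\nabla\T_1\xi\|\le C(\|\nabla\T_r\xi\|+\|\xi\|)$ for $0\le r\le1$. Averaging over $r$ shows that $\nabla\T_1$ is bounded. Hence so is $\nabla\T_{t+1}$.

Let $P$ be an orthogonal projection of finite rank in $\fK$. Then $\Gamma(P)(N+1)^{-1/2}$ is compact, and so $\Gamma(P)\T_{t+1}$ is compact. From $1-\Gamma(P)\le d\Gamma(1-P)$ and \eqref{grad},
\begin{align*}
\|(1-\Gamma(P))\T_{t+1}\|&\le\|((1-P)\otimes1)\nabla\T_t\T_1\|\\
&\le e^{-\mu t}\|\T_t\|\,\|\nabla\T_1\|+C_t\max_l\sup_{0\le r\le t}\|(1-P)Z_rv_l\|.
\end{align*}
The vectors $Z_rv_l$, $0\le r\le t$, form a compact set, so the last term tends to zero as $P\uparrow1$. The essential norm of $\T_{t+1}$ is therefore at most $Ce^{-\mu t}\|\T_t\|$. If $r_0$ is the spectral radius of $\T_1$, it follows that its essential spectral radius is at most $e^{-\mu}r_0$.

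If $r_0<1$, then \eqref{asymT} holds with an empty sum. Otherwise the spectrum of $\T_1$ on the circle $|\zeta|=r_0$ consists of finitely many poles of the resolvent, with Riesz projections of finite rank, and the rest of the spectrum lies in a smaller disc. For $\eta,\xi$ in the two total sets, the function
\[
\la\eta,(\zeta-\T_1)^{-1}\xi\ra=\sum_{n\ge0}\zeta^{-n-1}\la\eta,\T_n\xi\ra
\]
extends to $|\zeta|>1$ and is $O((|\zeta|-1)^{-1})$ there. The leading Laurent coefficient at a pole has a non-zero matrix element between these sets. Hence $r_0=1$ and the poles are simple.

Let $\Pi$ be the sum of their Riesz projections. It commutes with $\T_t$, and $\T_t(1-\Pi)$ decays exponentially. On the finite dimensional range of $\Pi$ we have $\T_t=e^{tM}$, where $e^M$ is diagonalisable with eigenvalues of modulus one. So $M$ is diagonalisable with imaginary eigenvalues.
\end{proof}

\subsection{Properties of the limit projection}
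From now on $\T_t$ is generated by \eqref{ourL}. Since $\|\tau_t(A)\|=\|A\|$, formula \eqref{repr} shows that Proposition \ref{qc} applies. Put $\Pi=\sum_\nu\Pi_\nu$ and choose $t_n\to\infty$ such that $e^{i\nu t_n}\to1$ for each $\nu$. Then $\T_{t_n}\to\Pi$ in norm. Hence for $A\in\mathfrak A$ the weak limit
\begin{equation}\label{Y}
Y=\lim_n\tau_{t_n}(A)
\end{equation}
exists, and it is a bounded operator with symbol $\Pi\hat A$.

For $u\in L^1(\R;\C^m)$ let $S_r[u]$ solve
\[
\dot S_r=-i\sum_ju_j(r)Q_j(r)S_r,\qquad S_0=1,
\]
and let $S[u]$ be its norm limit as $r\to+\infty$. Both $S[u]$ and its inverse are entire in $u$ and are bounded by $\exp(\sum_j\|Q_j\|\|u_j\|_1)$. We write $u^t=u(\cdot-t)$. The next lemma is our substitute for an invariant state.

\begin{lemma}\label{key}
Assume \eqref{E} and \eqref{W}, and let $Y$ be as in \eqref{Y}. For each $u\in L^1(\R;\C^m)$, the commutator $[Y,S[u^t]]$ tends strongly to zero as $t\to+\infty$.
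\end{lemma}
\begin{proof}
By \eqref{W}, the Gram matrix of the $g_j(s)$ has a continuous inverse. So the functions $\la f(s),g_j(s)\ra_\fg$ can be prescribed arbitrarily in $C_c^\infty(\R)$, and the $u^f$ of \eqref{uf} include a dense subset of $L^1(\R;\C^m)$. By uniform boundedness and local Lipschitz continuity of $S$, it suffices to take $u=u^f\in L^1$ with $f\ne0$, and to test on $\Psi=\psi\otimes e(z)$.

On $\cD$ we have $e^{a(f)}\phi(g_{j,r})=(\phi(g_{j,r})+u_j(r))e^{a(f)}$. By \eqref{G}, $e^{a(f)}G_re^{-a(f)}$ and $G_rS_r[u]$ solve the same equation, so they coincide. Also $e^{a(f)}W(h_r)=e^{i\la f,h_r\ra}W(h_r)e^{a(f)}$. Since $\tau_r(A)=G_r^{-1}\tau_r^0(A)G_r$, for $A=B\otimes W(h)$ we obtain
\[
e^{a(f)}\tau_r(A)=e^{i\la f,h_r\ra}S_r[u]^{-1}\tau_r(A)S_r[u]\,e^{a(f)}.
\]
Let $r=t_n\to\infty$ and note that $\la f,h_r\ra\to0$. By linearity we get, for every $Y$ as in \eqref{Y} and all $\Phi\in\cD$,
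\[
\la e^{a^*(f)}\Phi,Y\Psi\ra=e^{\la f,z\ra}\la\Phi,S[u]^{-1}YS[u]\Psi\ra.
\]
Now replace $f$ by $\bar\zeta f_t$, $\zeta\in\C$, which replaces $u$ by $\zeta u^t$. The entire functions
\[
F_t(\zeta)=e^{\zeta\la f_t,z\ra}S[\zeta u^t]^{-1}YS[\zeta u^t]\Psi
\]
are locally bounded, uniformly in $t$. Comparing Taylor coefficients, we see that $\Xi=Y\Psi$ is in the domain of every power of $a(f_t)$, with $a(f_t)^n\Xi=F_t^{(n)}(0)$. By Cauchy's estimate,
\begin{equation}\label{Cauchy}
\sup_t\|a(f_t)^n\Xi\|\le C\,2^{-n}n!\,.
\end{equation}

Let $P_t$ be the projection on $(\ker a(f_t))^\perp$. We have $P_t\le\|f\|^{-2}a^*(f_t)a(f_t)$, and $f_t\to0$ weakly, so $P_t\to0$ strongly. For $n\ge1$, the spectral theorem for the number operator of the mode $f_t$ gives
\[
\|a(f_t)^n\Xi\|^2=\la P_t\Xi,a^*(f_t)^na(f_t)^n\Xi\ra\le C_n\|P_t\Xi\|\big(\|a(f_t)^{2n}\Xi\|+\|\Xi\|\big)\longrightarrow0.
\]
By \eqref{Cauchy} and dominated convergence in the Taylor series, $F_t(1)\to\Xi$. As $\la f_t,z\ra\to0$, this means $(S[u^t]^{-1}YS[u^t]-Y)\Psi\to0$. It remains to multiply by $S[u^t]$.
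\end{proof}

\begin{prop}\label{null}
Assume \eqref{E} and \eqref{W}. Let $\mathcal G$ be the algebra generated by the $\T_t$, $t\ge0$, and all $Q_l^\rL$, $Q_l^\rR$. Then
\[
\Pi\,\mathbb G\,Q_j^\times\,\Pi=0\qquad\text{for all }\mathbb G\in\mathcal G\text{ and }j=1,\dots,m.
\]
\end{prop}
\begin{proof}
Write $Q_l[u]=\int u(r)Q_l(r)dr$. Let $u_1,\dots,u_p,u$ be scalar integrable functions supported in disjoint compact intervals of $(0,\infty)$, listed from left to right. Let each $\Theta_i$, $i\le p$, be either $Q_{l_i}^\rL$ or $Q_{l_i}^\rR$. Denote by $X_t$ the product of the $Q_{l_i}[u_i^t]$ over the indices of type $\rL$, with later times on the right. Denote by $X_t'$ the product over the indices of type $\rR$, with later times on the left.

Up to a power of $i$, both $X_t'$ and $Q_j[u^t]X_t'$ are mixed derivatives at zero of $S$, evaluated on linear combinations of the translated functions. By Lemma \ref{key}, Cauchy's formula and dominated convergence, their commutators with $Y$ tend strongly to zero. Hence so does
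\[
X_t\,[Y,Q_j[u^t]]\,X_t'=X_t\big([Y,Q_j[u^t]X_t']-Q_j[u^t][Y,X_t']\big).
\]

We compute the matrix elements of $X_t[Q_j[u^t],\tau_{t_n}(A)]X_t'$ by \eqref{repr}. We first let $n\to\infty$, and then let $t\to\infty$ along the same sequence. With $\T_{-r}$ denoting the inverse of $\T_r$ on the range of $\Pi$, we find that the continuous function
\[
\la\rho_{\Psi,\Psi'},\Pi\,\T_{r_1}\Theta_1\T_{r_2-r_1}\cdots\Theta_p\T_{r-r_p}Q_j^\times\,\T_{-r}\Pi\hat A\ra
\]
has zero integral against $u_1(r_1)\cdots u_p(r_p)u(r)$. Thus it vanishes for $0<r_1<\dots<r_p<r$, and by continuity also when some of these times coincide. The $\rho_{\Psi,\Psi'}$ are total and the vectors $\T_{-r}\Pi\hat A$ fill the range of $\Pi$, which proves the claim.
\end{proof}

\subsection{Ergodicity of the semigroup}
By Proposition \ref{null}, attaching a further bath through the $Q_j$ for a finite time has no effect on the limit. This remains true for an unphysical bath, and we choose one which cancels the original reservoirs.

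\begin{teo}\label{thmB}
Let $\dim\cK<\infty$ and assume \eqref{H}, \eqref{E} and \eqref{W}. There are a state $\omega_+$ on $\mathfrak A$ and constants $C,\kappa>0$ such that, for $A\in\mathfrak A$, $\Psi,\Psi'\in\mathcal E$ and $t\ge0$,
\begin{equation}\label{main}
|\la\Psi,\tau_t(A)\Psi'\ra-\omega_+(A)\la\Psi,\Psi'\ra|\le C\|\rho_{\Psi,\Psi'}\|\,\|\hat A\|\,e^{-\kappa t}.
\end{equation}
Moreover $\mathrm{Tr}(\rho\,\tau_t(A))\to\omega_+(A)$ for every density matrix $\rho$ on $\cK\otimes\cF(\fk)$.
\end{teo}
\begin{proof}
We show that $\Pi$ has rank one. On $\tilde\HH=M_d\otimes\cF(\fK\oplus\fK)=\HH\otimes\cF(\fK)$ take $\tilde Z_t=Z_t\oplus Z_t$ and
\[
\tilde v_j=v_j\oplus v_j,\qquad\tilde w_j^\rL=w_j^\rL\oplus(-w_j^\rL),\qquad\tilde w_j^\rR=w_j^\rR\oplus(-w_j^\rR).
\]
Let $\tilde\T_t$ be generated by
\[
\tilde\LL=\tilde\LL_0+\mathcal L+i\sum_j\big(Q_j^\times b^*(\tilde v_j)+Q_j^\rL b(\tilde w_j^\rL)-Q_j^\rR b(\tilde w_j^\rR)\big),\qquad\mathcal L=i[H_S,\cdot\,]-\sum_j(Q_j^\times)^2.
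\]
This is again of the form \eqref{gen}.

\emph{Step 1: comparison of the two semigroups.} Let $\iota\xi=\xi\otimes e(0)$, and let $c$, $c^*$ be the annihilation and creation operators of the second factor $\cF(\fK)$. Expand $\tilde\T_t\iota$ in a Dyson series around $\T_t\otimes\Gamma(Z_t)$. The perturbation is
\[
-\sum_j(Q_j^\times)^2+i\sum_j\big(Q_j^\times c^*(v_j)-Q_j^\rL c(w_j^\rL)+Q_j^\rR c(w_j^\rR)\big),
\]
and the series converges because $\T_t$ is locally bounded. The rightmost perturbation acts on the vacuum of the second factor, so its annihilation part drops out. Hence every term of positive order in $\iota^*\tilde\T_t\iota$ is an integral of sums of operators $\mathbb G\,Q_j^\times\T_r$ with $\mathbb G\in\mathcal G$. Proposition \ref{null} gives
\begin{equation}\label{compare}
\Pi\,\iota^*\tilde\T_t\,\iota\,\Pi=\T_t\Pi.
\end{equation}

\emph{Step 2: computation of $\tilde\T_t$.} We have $\la\tilde w_j^\rL,\tilde Z_r\tilde v_l\ra=\la\tilde w_j^\rR,\tilde Z_r\tilde v_l\ra=0$ for all $j,l,r$. So the Dyson series of $\tilde\T_t$ around $\Gamma(\tilde Z_t)$ can be normally ordered without producing any contraction. For $B,B'\in M_d$ and $F,F'\in\fK\oplus\fK$ this yields
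\begin{equation}\label{expl}
\la B\otimes e(F),\tilde\T_t\,B'\otimes e(F')\ra=e^{\la F,\tilde Z_tF'\ra}\la B,\Lambda_tB'\ra.
\end{equation}
Here $\Lambda_t$ is the propagator on $[0,t]$ of the finite dimensional equation
\[
\dot\Lambda(r)=\Lambda(r)\big(\mathcal L+\mathcal B_1(r)+\mathcal B_2(t-r)\big),
\]
with
\[
\mathcal B_1(r)=i\sum_j\la F,\tilde Z_r\tilde v_j\ra Q_j^\times,\qquad\mathcal B_2(r)=i\sum_j\big(\la\tilde w_j^\rL,\tilde Z_rF'\ra Q_j^\rL-\la\tilde w_j^\rR,\tilde Z_rF'\ra Q_j^\rR\big).
\]
Both $\mathcal B_1(r)$ and $\mathcal B_2(r)$ are $O(e^{-\mu r})$.

Since $\mathrm{Re}\la B,\mathcal LB\ra=-\sum_j\|[Q_j,B]\|^2$, the semigroup $e^{t\mathcal L}$ is contractive. By the same identity, an eigenvector of $\mathcal L$ with imaginary eigenvalue commutes with all $Q_j$ and is an eigenvector of $[H_S,\cdot\,]$. By Lemma \ref{closure} it is a scalar. Thus $e^{t\mathcal L}$ converges to a projection $P_0$ of rank one.

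\emph{Step 3: the limit.} Let $\Lambda^{(1)}_R$ and $\Lambda^{(2)}_R$ be the propagators on $[0,R]$ for $\mathcal L+\mathcal B_1(r)$ and $\mathcal L+\mathcal B_2(R-r)$ respectively. The first does not depend on $F'$, and the second does not depend on $F$. All the propagators are bounded by $\exp\int_0^\infty(\|\mathcal B_1\|+\|\mathcal B_2\|)$. By Duhamel's formula, uniformly in $t\ge2R$,
\[
\Lambda_t=\Lambda^{(1)}_Re^{(t-2R)\mathcal L}\Lambda^{(2)}_R+O(e^{-\mu R}).
\]
Therefore \eqref{expl} converges as $t\to\infty$, to $\lim_{R\to\infty}\la B,\Lambda^{(1)}_RP_0\Lambda^{(2)}_RB'\ra$. For each $R$ the last expression is a function of $(B,F)$ times a function of $(B',F')$. So all $2\times2$ minors of the limiting matrix elements vanish.

In particular the matrix elements \eqref{expl} are bounded in $t$, and Proposition \ref{qc} gives $\sup_t\|\tilde\T_t\|<\infty$. Hence $\tilde\T_t$ converges weakly to an operator of rank at most one. Taking $t=t_n$ in \eqref{compare}, we conclude that $\Pi$ has rank at most one.

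Since $\T_t\hat1=\hat1$, we have $\Pi=\Pi_0$, with range $\C\hat1$. Define $\omega_+$ by $\Pi\hat A=\omega_+(A)\hat1$. Then \eqref{main} follows from \eqref{repr} and \eqref{asymT}, and $\omega_+$ is a state because it is a limit of states. The last claim follows from the totality of $\mathcal E$ and $\|\tau_t(A)\|=\|A\|$.
\end{proof}

The vacuum $e(0)$ represents the product of the thermal states of the reservoirs. So the two theorems have the following consequence for the reduced dynamics.

\begin{coroll}
Let $\dim\cK<\infty$ and assume \eqref{H} and \eqref{E}. Suppose that either \eqref{W} holds, or the model is an equilibrium one satisfying \eqref{N}. Let $\rho_S(t)$ be the reduced density matrix at time $t$ for the initial state $\rho_S\otimes|e(0)\ra\la e(0)|$. Then there are a density matrix $\rho_\infty$ and constants $C,\kappa>0$, all independent of $\rho_S$, such that
\[
\|\rho_S(t)-\rho_\infty\|_1\le Ce^{-\kappa t}.
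\]
In the equilibrium case $\rho_\infty$ is the restriction of the coupled KMS state $\omega$.
\end{coroll}
\begin{proof}
Under \eqref{W} this is \eqref{main} with $A=B\otimes1$. In the other case, \eqref{repr} and \eqref{asymT} show that $\mathrm{Tr}(\rho_S(t)B)$ is a trigonometric polynomial plus $O(e^{-\kappa t})$, uniformly in $\rho_S$ and $\|B\|\le1$. By Theorem \ref{thmA} it converges to $\omega(B\otimes1)$, so the polynomial is constant.
\end{proof}

\begin{rem}
The rate $\kappa$ comes from a compactness argument, and we have no explicit lower bound for it. It would be interesting to determine its behaviour at large coupling, and its dependence on the length of a chain.
\end{rem}

\begin{rem}
Three cases are not settled here: unbounded coupling operators $Q_j$; spectral densities which are degenerate on a set of positive measure, as happens with a sharp ultraviolet cut-off or in the rotating wave approximation; and baths at unequal temperatures which violate \eqref{E} or \eqref{W}.
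\end{rem}

\end{document}
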